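\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
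\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Splinters in mixed characteristic]{On rational points and local fundamental groups of splinters in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a local splinter of mixed characteristic $(0,p)$, essentially of finite type over an excellent discrete valuation ring. We prove that $R$ is $\bQ_p$-rational, in every dimension and with no $\bQ$-Gorenstein hypothesis. When the residue field is finite, it follows that every birational modification of $\Spec R$ has a rational point in its closed fiber. In that case we also show that the local \'etale fundamental group is virtually prosolvable, and that semisimple $\ell$-adic local systems on the regular locus have finite geometric monodromy.
\end{abstract}
\maketitle

\section{Introduction}

We shall study the singularities described below.

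\begin{setup}\label{setup}
Let $V$ be an excellent discrete valuation ring of characteristic $0$ whose residue field $k$ has characteristic $p>0$. Let $X$ be an integral, flat, quasi-projective $V$-scheme and let $x$ be a point of its special fiber. We assume that $\sO_{X,x}$ is a \emph{splinter}, i.e., a direct summand of every finite extension domain.
\end{setup}

A \emph{quasi-resolution} of $X$ is a birational morphism $f\colon X'=Y/H\to X$, where $Y$ is a regular integral scheme, projective over $X$, and $H$ is a finite group of $X$-automorphisms of $Y$. Projective resolutions are the case $H=1$. By \cite[Theorem 5.13, Corollary 5.15]{dJ97}, every birational modification of $X$ is dominated by a quasi-resolution. One may also require that the preimage in $Y$ of a given proper closed subset lie in a strict normal crossings divisor. The singularity is \emph{$\bQ_p$-rational} if the geometric fibers of quasi-resolutions over $x$ have the $p$-adic \'etale cohomology of a point.

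In characteristic $p$, conditions of this kind were introduced in \cite{BE,PZ}. They control the number of rational points of the exceptional fiber modulo $p$. J.~Baudin proved that $F$-rational varieties are $\bQ_p$-rational, using a Witt vector form of Grauert--Riemenschneider vanishing \cite{Bau}. In mixed characteristic, congruences for the number of points were obtained by H.~Esnault \cite{Esn} and by Berthelot--Esnault--R\"ulling \cite{BER} for \emph{regular} models. Since B.~Bhatt's work \cite{Bha}, splinters are known to be Cohen--Macaulay and pseudo-rational, so it is natural to ask whether they are $\bQ_p$-rational. Our main result answers this question.

\begin{theoremA}[Theorem \ref{thm.main}]
In Setup \ref{setup}, every quasi-resolution $X'\to X$ satisfies $H^i(X'_{\bar x},\bQ_p)=0$ for all $i>0$.
\end{theoremA}

The first application concerns rational points. Part (b) extends the congruence of \cite{BER}, taken modulo $p$, from regular models to splinters.

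\begin{theoremB}[Corollaries \ref{cor.points} and \ref{cor.global}]
Let $X$ and $x$ be as in Setup \ref{setup}.
\begin{enumerate}
\item[(a)] If $x$ has residue field $\bF_q$, then $\#X'_x(\bF_q)\equiv 1 \bmod p$ for every quasi-resolution $X'$. In particular, every birational modification of $X$ has an $\bF_q$-point over $x$.
\item[(b)] Suppose that $k$ is finite, that $X$ is projective, and that all local rings of $X$ along its special fiber are splinters. If the generic fiber is geometrically connected and its structure sheaf has no higher cohomology, then $\#X(k)\equiv 1\bmod p$.
\end{enumerate}
\end{theoremB}

The second application concerns local \'etale fundamental groups. These are finite for complex KLT singularities \cite{Xu}, for strongly $F$-regular ones \cite{CST}, and for $\bQ$-Gorenstein BCM-regular ones in mixed characteristic \cite{CLMST}. The last two proofs bound the degree of a cover by means of a positive signature. We use rational points instead, which requires only the splinter condition.

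\begin{theoremC}[Theorem \ref{thm.classes}, Corollaries \ref{cor.reps} and \ref{cor.solvable}]
In Setup \ref{setup}, suppose that $x$ has residue field $\bF_q$. Let $U\subset\Spec\sO^{\mathrm h}_{X,x}$ be an open subset whose complement has codimension at least $2$. Set $\Pi=\pi_1^{\mathrm{\acute et}}(U)$ and $\pi=\ker\bigl(\Pi\to\Gal(\bar\bF_q/\bF_q)\bigr)$. Then:
\begin{enumerate}
\item[(a)] The lifts of Frobenius to $\Pi$ form finitely many conjugacy classes.
\item[(b)] Every semisimple lisse $\bar\bQ_\ell$-sheaf on $U$ has finite geometric monodromy. Up to constant twists, only finitely many are geometrically irreducible, counting all ranks together.
\item[(c)] The group $\pi$ has order prime to $p$ and contains an open prosolvable subgroup.
\end{enumerate}
\end{theoremC}

\begin{remark}
One expects $\pi$ to be finite. We do not prove this: Theorem C leaves open the possibility of an infinite tower of solvable covers. Theorem A is proved for arbitrary residue fields, but Theorem C only for finite ones.
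\end{remark}

\subsection{Outline of the paper}
Section \ref{sec.prelim} collects the facts about splinters that we need. Section \ref{sec.local} is local. There we take a $p$-adic class on the exceptional fiber and lift a multiple of it to a class with supports whose image in coherent cohomology is zero. The Cohen--Macaulay property handles all degrees but the top one, where we use Witt vectors of the absolute integral closure. In Section \ref{sec.global} we show that such a class is torsion, by placing it on a projective semistable scheme. As in \cite{BER}, this step combines $p$-adic Hodge theory with an injectivity theorem for alterations. Theorems A and B follow. In Section \ref{sec.pi} we apply Theorem B to all twisted forms of all covers of the singularity and obtain Theorem C.

\begin{convention}
For a scheme $Z$ we write $Z_0=Z\otimes\bF_p$, and we set $\Lambda_m=\bZ/p^m$. Cohomology is taken in the \'etale topology. For quasi-coherent sheaves and for $W_m(\sO/p)$ it agrees with Zariski cohomology. The ring map $\Lambda_m\to\sO_Z/p^m$ of sheaves on $Z_0$ is denoted by $\theta$, and so are the maps it induces on cohomology. A birational modification is a proper birational morphism from an integral scheme.
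\end{convention}

\section{Splinters and Witt vectors}\label{sec.prelim}

\subsection{Splinters}
Splinters are normal. The condition passes to localizations and descends along faithfully flat maps. It also passes to henselizations and strict henselizations \cite{DT}. We write $(-)^+$ for an absolute integral closure.

\begin{theorem}[{\cite[Theorems 3.1 and 5.1]{Bha}}]\label{thm.Bhatt}
Let $(S,\m)$ be an excellent normal henselian local domain of mixed characteristic $(0,p)$ and dimension $n+1$.
\begin{enumerate}
\item[(a)] $H^j_\m(S^+/p)=0$ for $j\neq n$.
\item[(b)] For every birational modification $T\to\Spec S$, the map $S^+/p\to R\Gamma(T^+,\sO/p)$ is an isomorphism.
\end{enumerate}
\end{theorem}

Both statements hold with $p^m$ in place of $p$, by d\'evissage. If $S$ is a splinter, then $S\to S^+$ is a filtered colimit of split injections. Hence
\begin{equation}\label{eq.pure}
H^j_\m(S)\hookrightarrow H^j_\m(S^+),\qquad H^j_\m(S/p^m)\hookrightarrow H^j_\m(S^+/p^m)
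\end{equation}
for all $j$ and $m$. In particular, $S$ is Cohen--Macaulay. We recall a standard consequence.

\begin{lemma}\label{lem.generic}
In Setup \ref{setup}, let $S=\sO_{X,x}^{\sh}$ and let $T\to\Spec S$ be the base change of a quasi-resolution. Then a power of $p$ annihilates the cone of $S\to R\Gamma(T,\sO_T)$.
\end{lemma}

\begin{proof}
Set $R=\sO_{X,x}$ and $d=\dim R$. Choose a blowup $Z\to\Spec R$ that is a resolution over $R[1/p]$. By Theorem \ref{thm.Bhatt}(b), $p$ acts invertibly on the cone of $S^+\to R\Gamma(Z_S^+,\sO)$, so this cone has no local cohomology. Thus the injection $H^d_\m(R)\to H^d_\m(S^+)$ factors through $H^d_\m(R\Gamma(Z,\sO_Z))$. By duality, the trace $\Gamma(Z,\omega_Z)\to\omega_R$ is surjective. Since $R$ is Cohen--Macaulay, Kempf's criterion shows that $R[1/p]$ has rational singularities.

The scheme $X'[1/p]$ has rational singularities too, being a finite quotient of a smooth variety in characteristic $0$. So the cone vanishes after inverting $p$. It is a bounded complex with finitely generated cohomology, and the lemma follows.
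\end{proof}

\subsection{Witt vectors}
On $Z_0$ we have the Artin--Schreier--Witt sequence
\begin{equation}\label{eq.ASW}
0\to\Lambda_m\to W_m(\sO_Z/p)\xrightarrow{F-1}W_m(\sO_Z/p)\to 0.
\end{equation}
The last ghost component defines a ring map
\[
w_m\colon W_m(\sO_Z/p)\to\sO_Z/p^m,\qquad (a_0,\dots,a_{m-1})\mapsto\sum_j p^j\tilde a_j^{\,p^{m-1-j}},
\]
where the $\tilde a_j$ are arbitrary lifts. Its restriction to $\Lambda_m$ is $\theta$. Writing $\mathsf R$ for restriction and $\mathsf V$ for Verschiebung, we have
\begin{equation}\label{eq.ghost}
w_m\equiv w_{m-1}\circ F\circ\mathsf R \pmod{p^{m-1}},\qquad w_m(\mathsf V^{m-1}c)=p^{m-1}c.
\end{equation}

Let $E$ be proper over a separably closed field of characteristic $p$. The groups $H^i(E,\Lambda_m)$ are finite and vanish for $i>\dim E$, and $R\Gamma(E,\bZ_p)$ is a perfect complex. Moreover,
\begin{equation}\label{eq.inj}
H^i(E,\Lambda_m)\to H^i(E,W_m\sO_E)\quad\text{is injective.}
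\end{equation}
Indeed, we may assume that the field is algebraically closed. Then $F-1$ is surjective on the finite length module $H^{i-1}(E,W_m\sO_E)$.

\section{Lifting classes from the exceptional fiber}\label{sec.local}

Work in Setup \ref{setup}. Let $(S,\m)$ be the strict henselization of $\sO_{X,x}$, of dimension $n+1$, and put $S_0=\Spec S/p$. Let $f\colon T\to\Spec S$ be the base change of a quasi-resolution. Its closed fiber $E$ is connected and has dimension at most $n$. On $S_0$ we consider the complexes
\[
\sC_m=\operatorname{cone}(\Lambda_m\to Rf_*\Lambda_m).
\]

\begin{proposition}\label{prop.local}
Suppose that one power of $p$ annihilates the cohomology sheaves of all the $\sC_m$ on $S_0\smallsetminus\{\m\}$. Then there is an integer $M$ with the following property. For all $i,m>0$ and all $\gamma\in H^i(E,\Lambda_m)$, there is a class $\xi\in H^i_E(T_0,\Lambda_m)$ such that
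\[
\xi|_E=p^M\gamma\qquad\text{and}\qquad\theta(\xi)=0\ \text{ in }H^i_E(T,\sO/p^m).
\]
\end{proposition}

\begin{proof}
By the hypothesis and Lemma \ref{lem.generic}, we can choose $N$ such that, for all $j$ and $m$, the integer $p^N$ annihilates $H^j(S_0\smallsetminus\{\m\},\sC_m)$ as well as the kernel and cokernel of
\begin{equation}\label{eq.compare}
H^j_\m(S/p^m)\to H^j_E(T,\sO/p^m).
\end{equation}
We show that $M=3N$ works.

Recall that $H^j_\m(S/p^m)=0$ for $j<n$. It follows that $H^j_\m(S_0,\Lambda_m)=0$ for $j<n$, and that $\theta\colon H^n_\m(S_0,\Lambda_m)\to H^n_\m(S/p^m)$ is injective. For $m=1$ this comes from \eqref{eq.ASW}, and the general case follows by d\'evissage. Comparing with \eqref{eq.compare}, we see that $p^N$ annihilates the kernel of $H^j_\m(S_0,\Lambda_m)\to H^j_E(T_0,\Lambda_m)$ for all $j\le n$.

\smallskip
\emph{The case $i<n$.} Proper base change gives $H^i(E,\Lambda_m)=H^i(S_0,\sC_m)$. Hence $p^N\gamma$ lifts to $H^i_\m(S_0,\sC_m)$. The exact sequence
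\[
H^i_E(T_0,\Lambda_m)\to H^i_\m(S_0,\sC_m)\to H^{i+1}_\m(S_0,\Lambda_m)\to H^{i+1}_E(T_0,\Lambda_m)
\]
then shows that $p^{2N}\gamma$ lifts to some $\xi'\in H^i_E(T_0,\Lambda_m)$. The group $H^i_E(T,\sO/p^m)$ is annihilated by $p^N$, so we may take $\xi=p^N\xi'$.

\smallskip
\emph{The case $i=n$.} Let $D$ be the closure of $T_0\smallsetminus E$ in $T_0$. Since $\dim T_0\le n$, we have $\dim(D\cap E)<n$. So $\gamma$ vanishes on $D\cap E$, and it comes from $H^n(T_0,j_!\Lambda_m)$, where $j$ is the open immersion of $T_0\smallsetminus D$. The sheaf $j_!\Lambda_m$ is supported on $E$. Therefore $\gamma$ lifts to $H^n_E(T_0,\Lambda_m)$. Multiplying a lift by $p^{3N}$, we get a class $\xi'$ with $\xi'|_E=p^{3N}\gamma$ such that $\theta(\xi')$ is the image of some $\beta\in H^n_\m(S/p^m)$ under \eqref{eq.compare}.

We will show that $\beta$ is the image of an \'etale class. Set
\[
P_m=H^n_\m\bigl(W_m(S/p)\bigr),\qquad P_m^+=H^n_\m\bigl(W_m(S^+/p)\bigr).
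\]
The local cohomology of $S/p$ is concentrated in degree $n$, so the sequences
\[
0\to P_1\xrightarrow{\mathsf V^{m-1}}P_m\xrightarrow{\ \mathsf R\ }P_{m-1}\to0
\]
are exact. The same holds for the $P^+_m$. By \eqref{eq.pure} and induction, $P_m\subset P_m^+$.

\begin{claim}\label{claim.descent}
Let $\alpha\in P_m^+$ satisfy $F\alpha=\alpha$. If $w_m(\alpha)$ lies in the subgroup $H^n_\m(S/p^m)$ of $H^n_\m(S^+/p^m)$, then $\alpha\in P_m$.
\end{claim}

\begin{proof}[Proof of claim]
This is trivial for $m=1$. For $m>1$, the class $w_{m-1}(\mathsf R\alpha)$ is the reduction of $w_m(\alpha)$, by \eqref{eq.ghost} and $F\alpha=\alpha$. By induction, $\mathsf R\alpha\in P_{m-1}$. Lift it to $\alpha'\in P_m$ and write $\alpha-\alpha'=\mathsf V^{m-1}c$ with $c\in P_1^+$. Consider the exact sequence
\[
0\to P_1\xrightarrow{p^{m-1}}H^n_\m(S/p^m)\to H^n_\m(S/p^{m-1}),
\]
which injects termwise into the corresponding exact sequence for $S^+$. The image of $c$ is $w_m(\alpha)-w_m(\alpha')$. This element lies in $H^n_\m(S/p^m)$ and reduces to zero, so it is the image of an element of $P_1$. Hence $c\in P_1$ and $\alpha\in P_m$.
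\end{proof}

By Theorem \ref{thm.Bhatt}(b) and d\'evissage,
\[
H^n_E\bigl(T^+,W_m(\sO/p)\bigr)=P_m^+,\qquad H^n_E(T^+,\sO/p^m)=H^n_\m(S^+/p^m).
\]
Let $\alpha\in P_m^+$ be the image of $\xi'$. Then $F\alpha=\alpha$ and $w_m(\alpha)=\beta$. By Claim \ref{claim.descent}, $\alpha$ is an $F$-fixed element of $P_m$. By \eqref{eq.ASW}, it comes from some $a\in H^n_\m(S_0,\Lambda_m)$, and $\theta(a)=\beta$.

Set $\xi=\xi'-f^*a$. Then $\theta(\xi)=0$. Also $(f^*a)|_E=0$, because $E$ maps to a geometric point and $n=i>0$. This settles the case $i=n$. For $i>n$ we have $\gamma=0$.
\end{proof}

\section{$\bQ_p$-rationality and rational points}\label{sec.global}

\subsection{Detecting $p$-adic classes}
Let $C$ be the completed algebraic closure of a complete discretely valued field of mixed characteristic $(0,p)$, and let $\kappa$ be its residue field. Then $C$ is also a completed algebraic closure of $W(\kappa)[1/p]$, as one sees by first adjoining $p$-power roots of lifts of a $p$-basis. Thus the results of \cite{CK} apply over $\sO_C$.

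\begin{lemma}\label{lem.semistable}
Let $\sZ$ be the base change to $\sO_C$ of a projective strictly semistable scheme. Let $\xi\in H^i(\sZ_0,\bZ_p)$. If $\theta(\xi)=0$ in $H^i(\sZ,\sO/p^m)$ for all $m$, then $\xi$ is torsion.
\end{lemma}

\begin{proof}
Let $Z$ be the adic generic fiber of $\sZ$. The map
\[
H^i(Z,\Lambda_m)\otimes\sO_C\to H^i(Z,\sO^+/p^m)
\]
is an almost isomorphism, by \cite[Theorem 5.1]{Sch} and d\'evissage. Hence $H^i(Z,\Lambda_m)$ injects into $H^i(Z,\sO^+/p^m)$. The image of $\xi$ in the latter group is that of $\theta(\xi)$. So $\xi$ maps to zero in $H^i(Z,\bZ_p)$.

Now let $A\Omega$ be the $\Ainf$-cohomology complex of the formal completion of $\sZ$, and put $M=H^i(\sZ_0,A\Omega)$. We use three results from \cite[Theorems 2.3, 5.4, 7.4 and Corollary 5.43]{CK}:
\begin{itemize}
\item $M[1/\mu]\cong H^i(Z,\bZ_p)\otimes\Ainf[1/\mu]$, where $\mu=[\epsilon]-1$;
\item $M[1/p]$ is a free $\Ainf[1/p]$-module;
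\item the base change of $R\Gamma(\sZ_0,A\Omega)$ to $W(\kappa)$ is the log crystalline cohomology of $\sZ_\kappa$.
\end{itemize}
The unit of $A\Omega$ gives a map $H^i(\sZ_0,\bZ_p)\to M$, compatible with both comparisons. The image of $\xi$ vanishes in $M[1/\mu]$. By freeness it vanishes in $M[1/p]$. So $\xi$ is torsion in log crystalline cohomology.

Finally, log crystalline cohomology maps to $\varprojlim_m H^i(\sZ_\kappa,W_m\sO)$, by projecting the log de Rham--Witt complex to degree $0$. The group $H^i(\sZ_0,\bZ_p)$ injects into this limit by \eqref{eq.inj}. Hence $\xi$ is torsion.
\end{proof}

To pass from semistable schemes to regular ones, we need the following case of the injectivity theorem of Berthelot--Esnault--R\"ulling.

\begin{theorem}[{\cite[Theorem 8.1]{BER}}]\label{thm.BER}
Let $Z'\to Z$ be a projective, surjective, generically finite morphism of degree $r$ between regular integral noetherian schemes that are finite-dimensional and flat over $\bZ_{(p)}$. Then $r$ annihilates the kernel of $H^i(Z_0,W_m\sO)\to H^i(Z'_0,W_m\sO)$ for all $i$ and $m$.
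\end{theorem}

\begin{proposition}\label{prop.global}
Let $V$ be an excellent discrete valuation ring of mixed characteristic $(0,p)$. Let $Y\to B$ be a projective morphism of quasi-projective $V$-schemes, with $Y$ regular and flat over $V$. Let $b$ be a closed point of the special fiber of $B$, put $S=\sO_{B,b}^{\sh}$, and let $\gamma\in H^i(Y_{\bar b},\bZ_p)$. Suppose that, for every $m$, the class $\gamma \bmod p^m$ is the restriction of some
\[
\xi_m\in H^i_{Y_{\bar b}}\bigl((Y_S)_0,\Lambda_m\bigr)\qquad\text{with }\theta(\xi_m)=0.
\]
Then $\gamma$ is torsion.
\end{proposition}

\begin{proof}
Completing $V$ preserves regularity and changes nothing modulo $p^m$, so we assume $V$ complete. Let $C$ be the completed algebraic closure of its fraction field. Apply \cite[Theorem 6.5]{dJ96} to each component of $Y$. We obtain a projective alteration $\sY^\circ\to Y$ and an open immersion $\sY^\circ\subset\sY$, where each component of $\sY$ is projective and strictly semistable over a finite extension of $V$.

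\begin{claim}\label{claim.torsion}
The pullback of $\gamma$ to $\sY^\circ_{\bar b}$ is torsion.
\end{claim}

\begin{proof}[Proof of claim]
Up to nilpotents, the geometric special fiber of $\sY$ over $V$ is a disjoint union of special fibers of $\sO_C$-schemes $\sZ$ as in Lemma \ref{lem.semistable}. Each $\sZ$ is a component of $\sY$, base changed from its own ring of definition. Fix one such $\sZ$. Let $\sZ^\circ$ be the preimage of $\sY^\circ$, and let $\Phi$ be the fiber of $\sZ^\circ\to B_{\sO_C}$ over $\bar b$. It suffices to show that $\gamma|_\Phi$ is torsion. Note that $\Phi$ is proper, hence closed in $\sZ_0$.

The henselization of $B_{\sO_C}$ at $\bar b$ is an $S$-algebra. By pullback and excision, $\xi_m$ therefore gives a class in $H^i_\Phi(\sZ_0,\Lambda_m)$ that is killed by $\theta$. Forgetting supports, we see that the finite sets
\[
\{\xi\in H^i(\sZ_0,\Lambda_m) : \theta(\xi)=0,\ \xi|_\Phi=\gamma|_\Phi \bmod p^m\}
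\]
are nonempty. They form an inverse system, so their limit is nonempty. An element of the limit is torsion by Lemma \ref{lem.semistable}, and it restricts to $\gamma|_\Phi$.
\end{proof}

By proper base change and \eqref{eq.inj}, the group $H^i(Y_{\bar b},\Lambda_m)=H^i((Y_S)_0,\Lambda_m)$ injects into $H^i((Y_S)_0,W_m\sO)$. Apply Theorem \ref{thm.BER} to the components of $\sY^\circ_S\to Y_S$. We find a positive integer, independent of $m$, that annihilates the kernel of $H^i(Y_{\bar b},\Lambda_m)\to H^i(\sY^\circ_{\bar b},\Lambda_m)$. With Claim \ref{claim.torsion}, this shows that $\gamma$ is torsion.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm.main}
In Setup \ref{setup}, let $f\colon X'=Y/H\to X$ be a quasi-resolution. Then $H^i(X'_{\bar x},\bQ_p)=0$ for all $i>0$.
\end{theorem}

\begin{proof}
We may assume that $X$ is affine and normal. Define $\sC_m$ on $X_0$ as in Section \ref{sec.local}. Call $z\in X_0$ \emph{good} if $H^i(X'_{\bar z},\bQ_p)=0$ for all $i>0$. The fibers of $f$ are connected, so $z$ is good exactly when one power of $p$ annihilates the cohomology of all the stalks $(\sC_m)_{\bar z}$.

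\begin{claim}\label{claim.uniform}
One power of $p$ works for all good points.
\end{claim}

\begin{proof}[Proof of claim]
Stratify $X_0$ into finitely many connected strata on which the cohomology sheaves of $\sC_1$ are locally constant. The complex $\sC_m$ is an iterated extension of copies of $\sC_1$, so its cohomology sheaves are locally constant on the same strata. Hence its stalk cohomology depends only on the stratum.
\end{proof}

Suppose that $x$ is not good. Localizations of splinters are splinters. After replacing $x$ by a generization, we may thus assume that all proper generizations of $x$ in $X_0$ are good. By Claim \ref{claim.uniform}, Proposition \ref{prop.local} applies.

Next we make $x$ a closed point. Choose $t_1,\dots,t_e\in\sO_{X,x}$ lifting a transcendence basis of its residue field over $k$. After shrinking $X$, they define a map $X\to\mathbb A^e_V$. Let $V_1$ be the local ring of $\mathbb A^e_V$ at the generic point of its special fiber. It is an excellent discrete valuation ring. Base change along $\Spec V_1\to\mathbb A^e_V$ is a localization, and it turns $x$ into a closed point of the special fiber of a flat affine $V_1$-scheme $X_1$ of finite type.

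Let $\gamma\in H^i(X'_{\bar x},\bZ_p)$ with $i>0$. Apply Proposition \ref{prop.local} to each $\gamma\bmod p^m$ and pull the resulting classes back to $Y$. Then Proposition \ref{prop.global}, over $V_1$ and with $B=X_1$, shows that $p^M\gamma$ is torsion on $Y_{\bar x}$. Since $H^i(X'_{\bar x},\bQ_p)=H^i(Y_{\bar x},\bQ_p)^H$, the class $\gamma$ is torsion. So $x$ is good, a contradiction.
\end{proof}

\subsection{Rational points}
Let $E$ be proper over $\bF_q$. By the trace formula \cite[Fonctions $L$ mod $\ell^n$ et mod $p$, Th\'eor\`eme 2.2]{SGA45}, the number $\#E(\bF_q)$ is congruent modulo $p$ to the trace of Frobenius on $R\Gamma(E_{\bar\bF_q},\bF_p)$. As $R\Gamma(E_{\bar\bF_q},\bZ_p)$ is perfect, this gives
\begin{equation}\label{eq.trace}
\#E(\bF_q)\equiv\sum_i(-1)^i\Tr\bigl(\mathrm{Frob}\mid H^i(E_{\bar\bF_q},\bQ_p)\bigr)\pmod p.
\end{equation}

\begin{corollary}\label{cor.points}
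In Setup \ref{setup}, suppose that $x$ has residue field $\bF_q$. Then every quasi-resolution satisfies $\#X'_x(\bF_q)\equiv1\bmod p$. Every birational modification of $X$, or of $\Spec\sO^{\mathrm h}_{X,x}$, has an $\bF_q$-point over $x$.
\end{corollary}

\begin{proof}
The congruence follows from Theorem \ref{thm.main} and \eqref{eq.trace}. Every modification of $X$ is dominated by a quasi-resolution. A modification of the henselization descends to an \'etale neighborhood of $x$ with the same residue field.
\end{proof}

\begin{corollary}\label{cor.global}
Under the hypotheses of Theorem B(b), $\#X(k)\equiv1\bmod p$.
\end{corollary}

\begin{proof}
The special fiber is geometrically connected by Zariski's theorem. By \eqref{eq.trace}, it suffices to show that every $\gamma\in H^i(X_{\bar k},\bZ_p)$ with $i>0$ is torsion.

Let $Y/H\to X$ be a quasi-resolution. By Theorem \ref{thm.main} and Claim \ref{claim.uniform}, we have $H^i(X_{\bar k},\bQ_p)=H^i(Y_{\bar k},\bQ_p)^H$. The modules $H^j(X,\sO_X)$ with $j>0$ are torsion. So some $p^N$ annihilates $H^i(X_{V^{\sh}},\sO/p^m)$ for all $m$, and thus $\theta(p^N\gamma)=0$. Now apply Proposition \ref{prop.global} with $B=\Spec V$.
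\end{proof}

\section{Local fundamental groups}\label{sec.pi}

\emph{In this section, $x$ has residue field $\bF_q$ and we use the notation of Theorem C.} Put $R=\sO_{X,x}^{\mathrm h}$ and let $K$ be its fraction field. By purity, $\Pi$ is a quotient of the fundamental group of the regular locus of $\Spec R$. All our assertions pass to quotients, so we take $U$ to be the regular locus. Write $\Pi=\Gal(\tilde K/K)$ and fix a lift $\phi\in\Pi$ of the arithmetic Frobenius. The group $\pi$ is the fundamental group of the preimage of $U$ in $\Spec R^{\sh}$.

\subsection{Covers}
The next lemma is the usual argument with the trace map; cf.\ \cite{CST}.

\begin{lemma}\label{lem.covers}
The normalization $S$ of $R$ in a finite subextension of $\tilde K/K$ is a splinter. The group $\pi$ has order prime to $p$.
\end{lemma}

\begin{proof}
The ring $S$ is local and $\Tr(\m_S)\subset\m_R$. As $S/R$ is \'etale in codimension $1$, we have $\Hom_R(S,R)=S\cdot\Tr$. Let $S'\supset S$ be a finite extension domain. A splitting $S'\to R$ can be written as $\Tr\circ\,\psi$ with $\psi\in\Hom_S(S',S)$. Then $\Tr(\psi(1))=1$, so $\psi(1)$ is a unit and $S\to S'$ splits.

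Apply this to a Galois cover $S$ of $R^{\sh}$ with group $G$, a finite quotient of $\pi$. There is an $s\in S$ with $\Tr(s)=1$. Since $G$ acts trivially on the residue field, $1\equiv|G|s \bmod \m_S$. So $p\nmid|G|$.
\end{proof}

\subsection{Lifts of Frobenius}

\begin{theorem}\label{thm.classes}
The coset $\pi\phi$ is a finite union of $\pi$-conjugacy classes.
\end{theorem}

\begin{proof}
Every $\sigma\in\pi\phi$ topologically generates a complement to $\pi$ in $\Pi$. So its $\pi$-class equals its $\Pi$-class, and we may count the latter.

Choose a quasi-resolution $X'=Y/H$ such that the preimage in $Y$ of the singular locus lies in a strict normal crossings divisor $\Delta$. For $K\subset L\subset\tilde K$, let $X'_L$ be the normalization of $X'\times_X\Spec R$ in $L$.

\begin{claim}\label{claim.fixed}
Every $\sigma\in\pi\phi$ fixes a point of $X'_{\tilde K}$ that lies over $X'_x(\bF_q)$.
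\end{claim}

\begin{proof}[Proof of claim]
Let $L$ be the fixed field of $\sigma$, and let $L'\subset L$ be finite over $K$. The normalization of $R$ in $L'$ has residue field $\bF_q$ and is a splinter by Lemma \ref{lem.covers}. It descends to a finite cover of an \'etale neighborhood of $x$, so it is the henselization of a local ring as in Setup \ref{setup}.

By Corollary \ref{cor.points}, the closed fiber of $X'_{L'}$ has a finite nonempty set of $\bF_q$-points. Taking the inverse limit over $L'$, we obtain a point of $X'_L$ over $x$ with residue field $\bF_q$. Since $X'_{\tilde K}=X'_L\otimes_RR^{\sh}$, there is exactly one point above it, and $\sigma$ fixes that point.
\end{proof}

The set $X'_x(\bF_q)$ is finite, and $\Pi$ acts transitively on the points above each of its elements. The theorem therefore follows from the next claim.

\begin{claim}\label{claim.decomposition}
Let $D\subset\Pi$ be the stabilizer of a point of $X'_{\tilde K}$ lying over $X'_x(\bF_q)$. Then $D\cap\pi\phi$ is a finite union of $D$-conjugacy classes.
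\end{claim}

\begin{proof}[Proof of claim]
The map $Y\to X'$ is finite. Hence, for a suitable closed point $y\in Y$, the image $D'$ of $\pi_1^{\mathrm{\acute et}}(\Spec\sO^{\mathrm h}_{Y,y}\smallsetminus\Delta)$ in $\Pi$ is an open subgroup of $D$. By Lemma \ref{lem.covers} and Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, the group $D'\cap\pi$ is a quotient of $\prod_{\ell\neq p}\bZ_\ell(1)^r$ for some $r$. An element of $D'$ lying over the $b$-th power of Frobenius acts on it as multiplication by $q^b$.

Choose an open normal subgroup $D''$ of $D$ contained in $D'$, and let $b$ be its index. Put $A=D''\cap\pi$. This is a topologically finitely generated abelian group, and $D\cap\pi\phi$ is a finite union of cosets $A\tau$. For each such $\tau$ we have $\tau^b\in D''$. Writing $A$ additively, we get
\[
(\tau-1)A\supset(\tau^b-1)A=(q^b-1)A.
\]
The $A$-conjugacy classes in $A\tau$ are indexed by $A/(\tau-1)A$, which is therefore finite.
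\end{proof}
This proves Theorem \ref{thm.classes}.
\end{proof}

\subsection{Representations and solvability}
Let $c$ be the number of conjugacy classes in $\pi\phi$. A representation of $\pi$ is \emph{invariant} if it is isomorphic to its conjugate by $\phi$.

\begin{corollary}\label{cor.reps}
Over any given algebraically closed field, $\pi$ has at most $c$ invariant irreducible representations of finite dimension, and each has finite image. Every continuous semisimple $\bar\bQ_\ell$-representation of $\Pi$ has finite image on $\pi$.
\end{corollary}

\begin{proof}
An invariant representation $\rho$ extends to the abstract group $\pi\rtimes\phi^{\bZ}$. By Theorem \ref{thm.classes}, the function $g\mapsto\Tr\rho(g\phi)$ on $\pi$ lies in a fixed space of dimension $c$ and takes at most $c$ values. For pairwise non-isomorphic irreducible $\rho$, these functions are linearly independent by the density theorem. This gives the bound.

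If $\rho$ is irreducible, choose $g_j\in\pi$ such that the $\rho(g_j)$ form a basis of the matrix algebra. Then $\rho(g)$ is determined by the numbers $\Tr\rho(gg_j\phi)$. Hence $\rho(\pi)$ is finite.

Finally, a semisimple representation of $\Pi$ is semisimple on $\pi$, and each constituent is invariant under some power $\phi^e$. Apply the above to the unramified extension of $R$ of degree $e$.
\end{proof}

By Schur's lemma, a geometrically irreducible sheaf is determined up to a constant twist by its restriction to $\pi$. This completes the proof of Theorem C(b).

Our last result relies on a consequence of the classification of finite simple groups: if $N$ is a non-abelian minimal normal subgroup of a finite group $\Gamma$, then some nontrivial irreducible complex character of $N$ extends to $\Gamma$ \cite[Theorems 2--4 and Lemma 5]{BCLP}.

\begin{corollary}\label{cor.solvable}
The group $\pi$ has an open prosolvable subgroup.
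\end{corollary}

\begin{proof}
Let $\pi'$ be the intersection of the kernels of the continuous invariant irreducible complex representations of $\pi$. It is normal in $\Pi$, and it is open in $\pi$ by Corollary \ref{cor.reps}.

Suppose that $\pi'$ is not prosolvable. Then some finite quotient $\Gamma$ of $\Pi$ has a non-abelian minimal normal subgroup $N$ contained in the image of $\pi'$. Take a representation of $\Gamma$ whose restriction to $N$ is irreducible and nontrivial. Its restriction to $\pi$ is irreducible, invariant, and nontrivial on $\pi'$. This contradicts the definition of $\pi'$.
\end{proof}

\end{document}
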